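\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathbf g}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\cor}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The one-loop $c=1$ string from the path integral]{Matrix model agrees with path integral at one loop in the $c=1$ string}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
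We compute the one-loop scattering amplitudes of the $c=1$ string from the probabilistic path integral. For every $n\geq2$ and all Euclidean momenta with $0<|k_i|<1$, we integrate the $n$-point toric correlation function of Liouville theory at central charge $25$, coupled to a free boson, over the moduli space of tori with $n$ marked points.

As conjectured in physics, the result is the genus one amplitude of matrix quantum mechanics found by Moore, Plesser and Ramgoolam. The proof turns a BPZ equation into an exact recursion whose terms come from the boundary of the moduli space.
\end{abstract}
\maketitle

\section{Introduction}

The $c=1$ string has two descriptions. In Polyakov's \cite{Po}, an amplitude is the integral over a moduli space of Riemann surfaces of a correlation function of Liouville Conformal Field Theory (LCFT), multiplied by one of a free boson. In the other, the surfaces are discretised and summed by a quantum mechanical matrix model, which reduces to free fermions. The matrix model amplitudes were computed in \cite{MPR}, and the two descriptions are conjectured to agree in every genus.

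Polyakov's integrand is now well understood. It was constructed from the Gaussian Free Field (GFF) and Gaussian Multiplicative Chaos (GMC) in \cite{DKRV,DRV,GRV}. Baverez \cite{Ba} found the behaviour of the one-point function on long tori, including the factor $(\Im\tau)^{-3/2}$ that governs the convergence of moduli integrals. The full conformal bootstrap was then established in \cite{GKRV1,GKRV2,BGKRX}.

Much less is known about the integrals. In physics, tree amplitudes were obtained by analytic continuation from resonant momenta \cite{DFK}, and the torus partition function was computed in \cite{BK}. At one loop and generic momenta, the conjecture has been tested numerically for two points \cite{BRY} and for three points \cite{CWYZ}. A formula in all genera was derived in \cite{CER} from the proposed solution of another string theory. To our knowledge, no loop amplitude at generic momenta had been evaluated rigorously from the path integral. This paper proves the conjecture in genus one for any number of points.

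\subsection{Path integral}
For $\gamma\in(0,2]$ we put
\[\chi=\frac2\gamma,\qquad Q=\chi+\frac1\chi,\qquad q=\chi-\frac1\chi,\qquad l(x)=\frac{\Gamma(x)}{\Gamma(1-x)}.\]
The $c=1$ string is the case $\gamma=2$, where $\chi=1$ and $q=0$. We will reach it from $\gamma<2$.

Let $\mc C=\C/2\pi i\Z$ and $\T_\omega=\mc C/\omega\Z$, with $\omega=t+i\vartheta=-2\pi i\tau$. Let $g(x)=-\log|x|+o(1)$ be Green's function on $\T_\omega$. Let $\phi=X+c$, where $X$ is a GFF and $c\in\R$. In terms of circle averages, the vertex operators and the chaos measure are
\[V_\alpha(z)=\lim_{\varepsilon\to0}\varepsilon^{\frac{\alpha^2}2}e^{\alpha\phi_\varepsilon(z)},\qquad M(d^2x)=\mu\lim_{\varepsilon\to0}\varepsilon^{\frac{\gamma^2}2}e^{\gamma\phi_\varepsilon(x)}d^2x,\qquad\mu=\frac1{\pi l(\gamma^2/4)}.\]
This choice of $\mu$ is a normalisation. With it, $M$ converges as $\gamma\to2$ to a multiple of the critical chaos, which defines $M$ at $\gamma=2$.

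A \emph{tachyon} of momentum $k\in\R\setminus\{0\}$ is the product of $V_{Q-|k|}$ and a free boson operator of charge $\beta=q-k$. Their conformal dimensions are $\Delta=(Q^2-k^2)/4$ and $1-\Delta$. In genus $\g$ the momenta must satisfy
\begin{equation}\label{eq:cons}
k_1+\dots+k_n=q(2\g-2+n).
\end{equation}
On the torus, the Liouville and matter correlation functions are
\begin{equation}\label{eq:FG}
F=\frac1{\sqrt{2\pi t}}\int_\R\E\Big[\prod_iV_{Q-|k_i|}(z_i)\,e^{-M(\T_\omega)}\Big]dc,\qquad
G=\frac1{\sqrt{2\pi t}}\prod_{i<j}e^{-\beta_i\beta_jg(z_i-z_j)}.
\end{equation}
We have left out a factor $|\eta(\tau)|^{-2}$ from each, because the ghosts cancel both. The \emph{one-loop amplitude} is
\begin{equation}\label{eq:A1}
\mc A_1(k_1,\dots,k_n)=\frac12\int d^2\omega\int_{\T_\omega^{n-1}}FG\;d^2z_2\cdots d^2z_n,
\end{equation}
where $\tau$ ranges over a fundamental domain of $\mathrm{PSL}(2,\Z)$. The factor $\frac12$ makes this the orbifold integral over $\mc M_{1,n}$.

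On the sphere, $F=\int e^{-2Qc}\,\E[\prod_i V_{Q-|k_i|}(z_i)e^{-M(\C)}]dc$, where $\phi=X+c-2Q\log\max(1,|x|)$ and $X$ has mean zero on the unit circle. This is half the correlation function of \cite{KRV2}. With $G=\prod_{i<j}|z_i-z_j|^{\beta_i\beta_j}$, the \emph{tree amplitude} is
\[\mc A_0(k_1,\dots,k_n)=|z_1-z_2|^2|z_1-z_3|^2|z_2-z_3|^2\int_{\C^{n-3}}FG\;d^2z_4\cdots d^2z_n.\]

\subsection{Matrix model}
Consider a fermion with energies $\epsilon\in\R$, whose vacuum fills $\epsilon<0$. Let $\mathsf j_k$ be the bilinear that lowers the energy by $k$, so that $[\mathsf j_k,\mathsf j_{k'}]=k\delta(k+k')$. Let $\mathsf S$ be the second quantisation of multiplication by $\hbar^\epsilon\Gamma(\frac12+\frac1\hbar+\epsilon)/\Gamma(\frac12+\frac1\hbar)$. The amplitudes $\mc S_\g$ of \cite{MPR} are defined by the expansion
\[\Big\langle0\Big|\prod_{k_i<0}\mathsf j_{-k_i}\;\mathsf S\prod_{k_i>0}\mathsf j_{-k_i}\Big|0\Big\rangle_{\rm connected}=\delta\Big(\sum_i k_i\Big)\sum_{\g\geq0}\hbar^{2\g-2+n}\mc S_\g(k_1,\dots,k_n).\]
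They are continuous, piecewise polynomial, symmetric, and invariant under $k\mapsto-k$.

We use them through the flow equations of \cite{DMP}. Attach formal variables $\mathsf t_k$, called sources, to finitely many momenta $k$, and put
\[\cor{T_{p_1}\cdots T_{p_m}}_\g=\sum_{N\geq0}\frac1{N!}\sum_{k_1,\dots,k_N}\mc S_\g(p_1,\dots,p_m,k_1,\dots,k_N)\,\mathsf t_{k_1}\cdots\mathsf t_{k_N},\]
keeping only the terms of total momentum zero. Define
\begin{align*}
W(\lambda)&=1+\sum_{k>0}k\mathsf t_ke^{k\lambda}+\sum_{k>0}\big(\cor{T_k}_0+\hbar^2\cor{T_k}_1\big)e^{-k\lambda},\\
\mathsf b(\lambda)&=\sum_{k>0}e^{-k\lambda}\int_0^k\cor{T_rT_{k-r}}_0\,dr.
\end{align*}
For $p>0$, and modulo $\hbar^4$, the series $\cor{T_{-p}}_0+\hbar^2\cor{T_{-p}}_1$ is the coefficient of $e^{p\lambda}$ in
\begin{equation}\label{eq:flow}
\frac{W^{p+1}}{p+1}+\frac{\hbar^2}{24}\Big(p(p-1)W^{p-2}W''-p(p+1)W^{p-1}+12pW^{p-1}\mathsf b\Big).
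\end{equation}
We recall the derivation in Section \ref{sec:flow}. Equation \eqref{eq:flow} determines $\mc S_0$ and $\mc S_1$ by induction on the number of negative momenta. For instance, if $k_1,\dots,k_m>0$ have sum $p$, then
\begin{equation}\label{eq:1tom}
\mc S_1(-p,k_1,\dots,k_m)=\frac{k_1\cdots k_m}{24}\,p(p-1)\cdots(p-m)\Big(\sum_ik_i^2-p-1\Big).
\end{equation}

\subsection{Main result and outline}

\begin{theorem}\label{thm}
Let $\gamma=2$ and $n\geq2$. Suppose that $0<|k_i|<1$ for all $i$ and $\sum_ik_i=0$. Then the integral \eqref{eq:A1} converges, and
\[\mc A_1(k_1,\dots,k_n)=\frac{(-1)^n\pi^{n-1}}2\prod_{i=1}^n\frac{\Gamma(1-|k_i|)}{\Gamma(1+|k_i|)}\;\mc S_1(k_1,\dots,k_n).\]
\end{theorem}

The ratios of Gamma functions are the usual leg factors. By \eqref{eq:1tom}, the theorem gives the two amplitudes studied numerically in \cite{BRY,CWYZ}.

\begin{corollary}
Let $\gamma=2$, $0<k<1$, and $x,y>0$ with $x+y=k$. Then
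\begin{align*}
\mc A_1(k,-k)&=\frac\pi{48}\,\frac{(1-k)(1+k-k^2)}{l(k)^2},\\
\mc A_1(k,-x,-y)&=\frac{\pi^2}{48}\,\frac{(1-k)(2-k)(1+k-x^2-y^2)}{l(k)\,l(x)\,l(y)}.
\end{align*}
\end{corollary}

\begin{remark}
The two-point amplitude blows up as $k\to1$, so the bound on the momenta cannot simply be dropped. At real energies the moduli integrals diverge, and they are defined by analytic continuation from the Euclidean region. We prove nothing in genus $\g\geq2$; Section \ref{sec:heur} explains where the method stops.
\end{remark}

\subsection{Steps of the proof}
For $k>0$ put $L(k)=\chi/l(k/\chi)$ and $L(-k)=\chi^{-1}/l(\chi k)$. Note that $L(r)L(\chi-r)=\chi^2$ for $0<r<\chi$. For $\g\in\{0,1\}$ we normalise the two families of amplitudes by
\begin{equation}\label{eq:norm}
\mc A_\g=\frac{\pi^{2\g-3+n}}2\prod_iL(k_i)\;a_\g,\qquad\qquad\mc S_\g=(-1)^{\g-3+n}\prod_i|k_i|\;\mathsf a_\g.
\end{equation}
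Theorem \ref{thm} says that $a_1=\mathsf a_1$ at $\gamma=2$. We will show that both sides obey the same recursion. For $\gamma<2$ its initial values are computed in Appendix \ref{app:dozz}:
\begin{equation}\label{eq:init}
a_0(k_1,k_2,k_3)=1\quad\text{if }\sum_i|k_i|<Q,\qquad\qquad a_1(q)=\frac1{24}.
\end{equation}
In the next three propositions, $n\geq4$ if $\g=0$ and $n\geq2$ if $\g=1$.

\begin{proposition}\label{prop:conv}
The amplitude $\mc A_\g$ is finite if $|k_i|+|k_j|<Q$ for all $i\neq j$. For each $\eta>0$, it is bounded uniformly over $\gamma$ close to $2$ and momenta with $|k_i|+|k_j|\leq2-\eta$ for all $i\ne j$. If $\gamma\to2$ and such momenta tend to non-zero limits, then $\mc A_\g$ tends to the corresponding amplitude at $\gamma=2$.
\end{proposition}

To state the recursion, write the momenta as $(k,k_I)$, where $I=\{2,\dots,n\}$ and $k_S=(k_i)_{i\in S}$. Assume \eqref{eq:cons} and
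\begin{equation}\label{eq:hyp}
k<1/\chi,\qquad\qquad0<|k_i|<k-q\quad\text{for all }i\in I.
\end{equation}
If $\g=1$, let $J=I$. If $\g=0$, choose two indices in $I$, denoted $+$ and $-$, such that $k_+>0$ unless all the $k_i$, $i\in I$, are negative. Then let $J=I\setminus\{+,-\}$. For $S\subset J$ put $r_S=k+\sum_{i\in S}(k_i-q)$.

\begin{proposition}\label{prop:rec}
Let $\gamma\in(\sqrt2,2)$. Assume \eqref{eq:hyp}, and that no $r_S$ equals $0$ or $\chi$. Then
\begin{equation}\label{eq:rec}
\begin{aligned}
\frac{a_\g(k,k_I)}{\chi-k}={}&\sum_{\substack{\emptyset\neq S\subset J\\0<r_S<\chi}}a_0(k-\chi,k_S,\chi-r_S)\,a_\g(r_S,k_{I\setminus S})\\
&+\frac\g{24}\int_0^\chi a_0(k-\chi,k_I,r,\chi-r)\,dr.
\end{aligned}
\end{equation}
\end{proposition}

Call the momenta \emph{generic} if $1$ and the $k_i$, $i\in I$, are linearly independent over $\mathbb Q$.

\begin{proposition}\label{prop:mm}
Let $\chi=1$ and $q=0$. For generic momenta satisfying \eqref{eq:hyp}, the matrix model amplitudes $\mathsf a_0,\mathsf a_1$ satisfy \eqref{eq:rec}.
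\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm}]
By Proposition \ref{prop:conv} and a diagonal argument, the amplitudes at $\gamma=2$ are continuous in the momenta. They are also invariant under $k\mapsto-k$. So it is enough to prove $a_\g=\mathsf a_\g$ for generic momenta in $(-1,1)$, the largest of which in absolute value is some $k>0$. For $\gamma<2$ we keep $k_I$ fixed and replace $k$ by $k+q(2\g-2+n)$. Proposition \ref{prop:rec} applies for $\gamma$ close to $2$, and we let $\gamma\to2$.

For $\g=0$, every term of \eqref{eq:rec} converges by Proposition \ref{prop:conv} or \eqref{eq:init}. Since $\mathsf a_0=1$ for three points, Proposition \ref{prop:mm} and induction on $n$ give $a_0=\mathsf a_0$ whenever all $0<|k_i|<1$. For four points the recursion reads $a_0=1-\max_i|k_i|$.

Now let $\g=1$. The integrand in \eqref{eq:rec} is uniformly bounded, because $L(r)L(\chi-r)=\chi^2$, so we may pass to the limit in the integral. The terms with $S\neq I$ converge as before. Since $r_I=q$, the term $S=I$ is $\frac1{24}a_0(k-\chi,k_I,1/\chi)$.

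If $n=2$, this term equals $\frac1{24}$, and we obtain
\[a_1(k,-k)=\frac{1-k}{24}\Big(1+\int_0^1\min(k,1-k,r,1-r)\,dr\Big)=\frac{(1-k)(1+k-k^2)}{24}.\]
This is $\mathsf a_1(k,-k)$ by \eqref{eq:1tom}. If $n\geq3$, the term $S=I$ tends to $0$, since $\mc A_0$ stays bounded while $L(1/\chi)\to\infty$. Hence $a_1$ satisfies \eqref{eq:rec} at $\gamma=2$, and we conclude by Proposition \ref{prop:mm} and induction on $n$.
\end{proof}

Section \ref{sec:back} collects the background, and Section \ref{sec:proofs} proves the three propositions.

\section{Background}\label{sec:back}

\subsection{Gaussian Multiplicative Chaos}\label{sec:gmc}
We use Girsanov's theorem, Kahane's convexity inequality and the conformal covariance of correlation functions as in \cite{DKRV,DRV}. For $\gamma<2$, the measure $M$ has no atoms, and the mass of a ball has moments of all orders in $(-\infty,\chi^2)$. If $\alpha<Q$, then $\int_{|x|<1}|x|^{-\gamma\alpha}dM$ has moments of all orders less than $\min(\chi^2,\chi(Q-\alpha))$.

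\emph{Reflection.} Let $0<p<1/\chi$. Let $\mathsf I=\int_{|x|<1}|x|^{-\gamma(Q-p)}dM$, for the field of covariance $-\log|x-y|$ in the unit disc. The tail estimate and the formula for the reflection coefficient in \cite{KRV2} give
\begin{equation}\label{eq:tail}
\E[e^{-w\mathsf I}]-1\underset{w\to0}\sim R(Q-p)\,w^{\chi p},\qquad R(Q-p)=-\frac{L(p)L(-p)}{p^2}.
\end{equation}

\emph{Critical limit.} As $\gamma\to2$ we have $\mu\sim1/(\pi(2-\gamma))$, and $M$ converges weakly in probability to a multiple of the critical chaos \cite{APS}, \cite[Theorem 3.1]{Pow}. The limit has no atoms and charges every open set. We need two consequences.

First, the negative moments of the mass of a ball are bounded as $\gamma\to2$. Indeed, the logarithm of the mass is a convex function of the field. By Ehrhard's inequality \cite{Eh}, the Gaussian quantile of its distribution function is concave. These logarithms are tight, so their lower tails are uniformly Gaussian.

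Second, for $0<\alpha<2$,
\begin{equation}\label{eq:small}
\int_{|x|<\delta}|x|^{-\gamma\alpha}dM\to0\quad\text{in probability, as }\gamma\to2\text{ and then }\delta\to0.
\end{equation}
To see this on a torus, weight the field by the total mass of its $\alpha$-chaos and sample a point from that chaos. The new law of the field is absolutely continuous, so $M$ still converges to a measure without atoms. By Girsanov's theorem and translation invariance, this is \eqref{eq:small}. The sphere follows by local absolute continuity.

\subsection{Gaussian Free Field on a degenerating surface}\label{sec:charts}
In genus $0$ we send two marked points $z_\pm$ to the ends of $\mc C$. Their insertions become drifts $-|k_\pm|$ for the radial Brownian motion, together with a weight $e^{-(|k_+|+|k_-|)c}$. On the torus,
\[g(x)=-\log|E(x)|+\frac{(\Re x)^2}{2t},\qquad E(x)=2\sinh\frac x2\prod_{m\geq1}\frac{(1-e^{x-m\omega})(1-e^{-x-m\omega})}{(1-e^{-m\omega})^2}.\]
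The same formulae hold on $\mc C$ with $t=\infty$.

Cover the Deligne--Mumford space $\overline{\mc M}_{\g,n}$ by finitely many plumbing charts. In each chart, circles cut the surface into three kinds of regions.
\begin{itemize}
\item The \emph{legs} are punctured discs around the marked points, or ends of $\mc C$. We view them as half-infinite cylinders of circumference $2\pi$.
\item The \emph{necks} $e$ are cylinders of circumference $2\pi$ and length $t_e\geq1$. A \emph{cluster neck} is a round annulus surrounding several marked points. It is centred at one of them, which is $z_1$ if possible. A \emph{straight neck} is a region $\{s<\Re x<s'\}$.
\item The \emph{pieces} $v$ stay in a compact family after rescaling.
\end{itemize}
The coordinates of the chart are the $t_e+i\vartheta_e$ and some bounded coordinates $\mathbf w$. Varying $t_e+i\vartheta_e$ alone rescales and rotates a cluster, or lengthens and twists a straight neck. All densities in a chart are taken with respect to $d\mathbf w\prod_edt_e\,d\vartheta_e$, and $\lesssim$ is uniform over the chart.

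Let $\rho^{-2}|dx|^2$ be a metric which is standard on necks and legs and has bounded geometry on the pieces. Collapsing the pieces, and the circles of the cylinders, gives a map $\varpi$ onto a metric graph $\Gamma$. Then $\log\rho=-d\circ\varpi+O(1)$, where $d$ is the distance travelled inwards along cluster necks and along the legs around finite points. Let $\mathsf p_t$ be the heat kernel of standard Brownian motion. The next lemma extends the radial/angular decomposition used in \cite{Ba}; compare also \cite{GRV}.

\begin{lemma}\label{lem:dec}
Under the free field measure, including the factor $(2\pi t)^{-1/2}$ on the torus, $\phi=B\circ\varpi+Y$ with $B$ and $Y$ independent. Up to a bounded factor, the values of $B$ at the vertices have law $\prod_vdx_v\prod_{e=vv'}\mathsf p_{t_e}(x_v-x_{v'})$. Given these values, $B$ consists of independent Brownian bridges on the edges and Brownian motions on the legs. The field $Y$ is centred Gaussian, with covariance $\log_+(1/\mathrm{dist})+O(1)$ in the metric $\rho^{-2}|dx|^2$.
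\end{lemma}

\begin{proof}
We have $\frac1{2\pi}\int|\nabla(f\circ\varpi)|^2=\int_\Gamma f'^2$. So the orthogonal projection of $\phi$ onto such functions is the free field of $\Gamma$, and it is independent of the remainder $Y$. If $\Gamma$ has a loop, its length is $t+O(1)$, which accounts for the factor $(2\pi t)^{-1/2}$. Otherwise $t$ is bounded.

Let $\mathsf R$ be the effective resistance on $\Gamma$. Modulo functions of one variable, the covariance of $Y$ is
\[g(x-y)+\tfrac12\log\rho(x)+\tfrac12\log\rho(y)+\tfrac12\mathsf R(\varpi x,\varpi y).\]
At bounded flat distance, $g(x-y)=-\log|x-y|+O(1)$. At larger distances, $-2g(x-y)=s-s^2/t+O(1)$ with $s=|\Re(x-y)|\leq t$, and $s-s^2/t$ is the resistance on a circle. In both cases the display equals $\log_+(1/\mathrm{dist})+O(1)$. This remains true when we normalise $Y$ to have mean zero on one piece.
\end{proof}

\subsection{Derivation of the flow equation}\label{sec:flow}
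The operator $\mathsf S^{-1}\mathsf j_p\mathsf S$ is a fermion bilinear. Let $\epsilon$ be the mean of the two energies. By Stirling's formula its symbol is
\[(1+\hbar\epsilon)^p-\tfrac{\hbar^2}{24}p(p^2-1)(1+\hbar\epsilon)^{p-2}+\cdots.\]
Let $\mathsf j(\lambda)=\int\mathsf j_ke^{k\lambda}dk$. By bosonisation, the bilinear with symbol $e^{u\epsilon}$ is the mode $e^{p\lambda}$ of $u^{-1}\big({:}\exp\int_{\lambda-u/2}^{\lambda+u/2}\mathsf j{:}-1\big)$. In the presence of sources $\mathsf t_k/\hbar$, the current has mean $(W-1)/\hbar$ and normal ordered variance $\mathsf b+O(\hbar^2)$. With $u=\hbar v$, the mean of the exponential is therefore
\[e^{v(W-1)}\big(1+\hbar^2(v^3W''/24+v^2\mathsf b/2)+O(\hbar^4)\big).\]
Applying the symbol with $\hbar\epsilon=\partial_v$ at $v=0$ gives \eqref{eq:flow}.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:conv}}\label{sec:conv}
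Let $\gamma<2$ and fix a chart. A vertex $v$ of genus $\g_v$ and valence $n_v$ has \emph{charge}
\[\sigma_v=Q(2\g_v-2+n_v)-\sum_{\text{legs }i\text{ at }v}|k_i|.\]
Give the two halves of each edge opposite momenta $\pm k_e$, so that \eqref{eq:cons} holds at every vertex. If $\Gamma$ has a loop, this leaves one free momentum. Put $\mc G=\prod_ee^{-t_ek_e^2/2}$, integrated over the free momentum if there is one. Thus $\mc G\lesssim1$.

Let $B^*$ be the maximum of the $x_v$ and of the minima of $B$ over the unit intervals of the edges.

\begin{lemma}\label{lem:graph}
For every $K>0$, the density of the integrand of $\mc A_\g$ is
\begin{equation}\label{eq:graph}
\lesssim\mc G\int\prod_ve^{\sigma_vx_v}dx_v\prod_{e=vv'}\mathsf p_{t_e}(x_v-x_{v'})\;\E\big[e^{-K\max(B^*,0)}\,\big|\,(x_v)\big],
\end{equation}
uniformly for $\gamma$ close to $2$ and bounded momenta.
\end{lemma}

\begin{proof}
The measure $M$ is the chaos of $\phi+Q\log\rho$ in the metric $\rho^{-2}|dx|^2$. We therefore rename $B-Qd$ as $B$. By the Cameron--Martin formula, a cluster neck with outer end $v$ and inner end $v'$ then contributes $e^{Q(x_v-x_{v'})-Q^2t_e/2}$. An insertion at a finite point attached to $v$ contributes $e^{(Q-|k_i|)x_v+2\Delta_id(v)}$, and leaves a drift $-|k_i|$ on its leg. An end of $\mc C$ contributes $e^{-|k_\pm|x_v}$, times a normalising factor which cancels against its counterpart in $G$. The powers of $e^{x_v}$ add up to $\sigma_v$.

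By Girsanov's theorem and Lemma \ref{lem:dec}, the parts of the insertions that involve $Y$ give a bounded factor and a bounded shift of $Y$. Next, the total mass is at least a constant times $e^{\gamma B^*}$ times the $Y$-chaos of a ball of fixed radius, and this ball depends only on $B$. By Kahane's inequality and Section \ref{sec:gmc}, the chaos of the ball has bounded negative moments. This gives the expectation in \eqref{eq:graph}.

The function $G$ is the renormalised expectation of $\prod_je^{i\beta_j\phi(z_j)}$. By the same decomposition it is bounded by $\mc G$, times $e^{2(1-\Delta_i)d(v)}$ for each finite point and $e^{q^2t_e/2}$ for each cluster neck. Lebesgue measure on the positions gives $e^{-2d(v)}$ for each finite point and $e^{2t_e}$ for each cluster neck. Since $Q^2-q^2=4$, all these scale factors cancel.
\end{proof}

Consider a bridge of length $t_e$ from $x\leq h$ to $x'\leq h$. It stays below $h'\geq h$ with probability at most $2(h'-x)(h'-x')/t_e$. Its oscillation on every unit interval is at most $|x-x'|+t_e^{1/8}$, except with probability $\lesssim t_e^{-1}$. So the probability that all its minima over unit intervals are below $h$ is
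\[\lesssim t_e^{-3/4}(1+2h-x-x')^2.\]
Now write $e^{-K\max(B^*,0)}=\int_0^\infty Ke^{-Kh}\mathbf 1_{B^*\leq h}\,dh$ and use $\mathsf p_t\leq t^{-1/2}$. If all the charges are at least $\eta>0$ and $K>\sum_v\sigma_v$, the integrals over $x_v\leq h$ and over $h$ converge. The integral in \eqref{eq:graph} is then
\begin{equation}\label{eq:Pi}
\lesssim\Pi:=\prod_et_e^{-5/4}.
\end{equation}

If $|k_i|+|k_j|<Q$ for all $i\neq j$, then all the charges are positive. They are bounded below when $|k_i|+|k_j|\leq2-\eta$. Since $\Pi$ is integrable, this proves the first two assertions for $\gamma<2$.

For fixed moduli, Girsanov's theorem writes $F$ as an explicit factor times a negative moment of $\int w\,dM$, where $w$ has singularities $|x-z_i|^{-\gamma(Q-|k_i|)}$. This moment converges as $\gamma\to2$, by the weak convergence of $M$, by \eqref{eq:small} and by the uniform negative moments. Dominated convergence completes the proof.\qed

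\subsection{Proof of Proposition \ref{prop:rec}}
Here $\gamma$ and the momenta are fixed. Put $p=\chi-k$ and $\nu=\chi p$. By \eqref{eq:hyp} we have $0<\nu<1$.

\subsubsection{A conservation law}
Give $z_1$ the momentum $k_1=-p$. Insert at one more point $z$ the degenerate field $V_{-\chi}$, together with a matter charge $-\chi$. From now on $F$ and $G$ denote these $(n+1)$-point functions, and $\Phi=FG$. The density $\Phi$ has conformal weight $(-1,-1)$ in $z$. We write $d\mathbf m$ for the measure on the moduli in $\mc A_\g$.

Let $Z=E'/E=1/x+\mathsf ex+O(x^3)$, and note that $\mathsf e\to\frac1{12}$ as $t\to\infty$. Define
\[\xi=-\partial_\omega+\sum_iZ(z-z_i)\partial_{z_i},\qquad\mc Lf=\xi f-\chi^{-2}\big(\partial_z^2f+2\,\partial_z\log G\;\partial_zf\big).\]
On $\mc C$ we omit $\partial_\omega$ and the two ends.

\begin{lemma}\label{lem:weak}
Let $f$ be smooth and compactly supported on $\mc M_{\g,n+1}$, with weight $(0,2)$ in $z$. Then $\int\Phi\,\mc Lf\,d^2z\,d\mathbf m=0$.
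\end{lemma}

\begin{proof}
By Appendix \ref{app:bpz}, there is a function $\mathsf c$ of $\omega$ such that, in the sense of distributions,
\begin{equation}\label{eq:bpz}
\begin{aligned}
\Big(\chi^{-2}\partial_z^2+\xi-\sum_i\Delta_iZ'(z-z_i)+\mathsf c\Big)F&=0,\\
\Big(-\chi^{-2}\partial_z^2+\xi-\sum_i(1-\Delta_i)Z'(z-z_i)-\mathsf c\Big)G&=0.
\end{aligned}
\end{equation}
Multiply the first equation by $G$ and the second by $F$, and add:
\[-\partial_\omega\Phi+\sum_i\partial_{z_i}\big(Z(z-z_i)\Phi\big)+\chi^{-2}\partial_z\big(\partial_z\Phi-2\Phi\,\partial_z\log G\big)=0.\]
This proves the lemma for $f$ with small support. By \eqref{eq:xi}, the operator $\mc L$ is doubly periodic and has modular weight $(2,0)$ on such $f$. So the integrand is well defined on $\mc M_{\g,n+1}$, and a partition of unity gives the general case.
\end{proof}

The test function will be built from the quadratic differential
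\[\mc P=\mathsf e-Z'(z-z_1)=\wp(z-z_1)\ \text{ on }\T_\omega,\qquad\mc P=\frac1{4\sinh^2\frac{z-z_1}2}\ \text{ on }\mc C.\]
In a chart we measure all tensors in $z$ in the metric $\rho^{-2}|dz|^2$. Then $\mc P$ is bounded. At depth $s$ it is $1+O(e^{-s})$ on leg $1$, and $O(e^{-s})$ on the other legs.

Two kinds of neck are called \emph{active}. The first are the cluster necks around $z_1$, in the middle of which $\mc P\to1$. The second are the straight necks of the torus, in the middle of which $\mc P\to\frac1{12}$. On any other neck, and beyond it, $|\mc P|\lesssim e^{-s}$, where $s$ is the distance from the end of that neck nearer to $z_1$.

\subsubsection{Uniform bounds}
Suppose that $z$ lies on a neck $e=vv'$, at distance $s=ut_e$ from $v$, and put $r=\chi(1-u)$. Because of the extra matter charge, the half-edges at $v$ and $v'$ now carry momenta $k_e$ and $\chi-k_e$.

\begin{lemma}\label{lem:bound}
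On the pieces, $|\mc P|\Phi\lesssim\Pi$. At depth $s$ on a leg $i\neq1$, $|\mc P|\Phi\lesssim\Pi\,e^{\chi(|k_i|-k_i)s-s}$. On a neck $e$, for some $c>0$,
\[|\mc P|\Phi\lesssim\prod_{e'\neq e}t_{e'}^{-5/4}\times\begin{cases}t_e^{-1}&\text{if $e$ lies on the loop of $\Gamma$},\\|\mc P|\,t_e^{-1/2}e^{-t_e(k_e-r)^2/2}+e^{-ct_e}&\text{otherwise.}\end{cases}\]
\end{lemma}

\begin{proof}
The proof of Lemma \ref{lem:graph} applies, with an extra factor $e^{-\chi B(\varpi z)}$ and with balls chosen away from $z$. Suppose that $z$ is on a neck $e$, and discard the mass of $e$. For the bridge on $e$,
\begin{equation}\label{eq:tent}
\E[e^{-\chi B_s}]=e^{-rx_v-(\chi-r)x_{v'}}\,e^{\chi^2s(t_e-s)/2t_e},
\end{equation}
while the factor of $\mc G$ that belongs to $e$ is
\begin{equation}\label{eq:null}
e^{-k_e^2s/2-(\chi-k_e)^2(t_e-s)/2}=e^{-t_e(k_e-r)^2/2}\,e^{-\chi^2s(t_e-s)/2t_e}.
\end{equation}
The last factors in \eqref{eq:tent} and \eqref{eq:null} cancel. What remains is that $v$ and $v'$ lose the charges $\chi(1-u)$ and $\chi u$.

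If $z$ is in a piece, or on a leg attached to it, that vertex loses the whole charge $\chi$. On leg $i$ there is a further factor
\[e^{\chi|k_i|s+\chi^2s/2}\,e^{-((k_i+\chi)^2-k_i^2)s/2}=e^{\chi(|k_i|-k_i)s}.\]
If all the reduced charges are at least some small $\eta>0$, the lemma now follows as in \eqref{eq:Pi}. For $e$ on the loop, the second factor $t_e^{-1/2}$ comes from integrating \eqref{eq:null} over the free momentum.

Call a trivalent vertex with two legs a \emph{cherry}. By \eqref{eq:hyp}, every other vertex has $\sigma_v>\chi$. So does a cherry with legs $1$ and $j$, since then $\sigma_v-\chi=k-q-|k_j|$. It remains to treat a cherry $v'$ with legs $i,j\neq1$ and edge $e=vv'$. Say it loses the charge $\chi u$, where $u=1$ if $z$ lies beyond the neck, and suppose that
\[\kappa:=|k_i|+|k_j|+\chi u-Q+\eta>0.\]
Then $u$ is bounded below, and $\kappa\leq\chi u$. The inequality
\[\mathsf p_t(x_v-x_{v'})\leq t^{-1/2}e^{\kappa^2t/2}e^{\kappa(x_{v'}-x_v)}\]
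moves the charge $\kappa$ from $v$ to $v'$. The vertex $v$ loses at most $\chi$ in total, which it can afford. We must therefore absorb the factor $e^{\kappa^2t_e/2}$.

If $e$ is not active, then $|\mc P|\lesssim e^{-ut_e}$. This leaves $e^{-ct_e}$, because $\chi^2<2$. If $e$ is active, then $\g=0$ and $\{i,j\}=\{+,-\}$. When all the $k_i$ are negative we have $|k_+|+|k_-|<k<1/\chi$, so $\kappa>0$ is impossible. Otherwise $k_+>0$, and the matter factor of $e$ is $e^{-t_e\tilde k^2/2}$ with $\tilde k=k_++k_--q+\chi u$. Since $\tilde k-\kappa\geq2/\chi-2|k_-|-\eta>0$, we again obtain $e^{-ct_e}$.
\end{proof}

\subsubsection{Fusion with the first insertion}
The next lemma is a version of the fusion with reflection of \cite{KRV2}. Put $y=z-z_1$, and let $\Phi_k$ be the integrand of $\mc A_\g(k,k_I)$.

\begin{lemma}\label{lem:fusion}
\textup{(i)} At depth $s$ on leg $1$, $\Phi=e^{2\nu s}(\Phi_0+O(e^{-\nu s}\Pi))$, where $\Phi_0\lesssim\Pi$ does not depend on $z$. For moduli in a compact set, the same holds on any leg with $k_i<0$, with $\chi|k_i|$ in place of $\nu$.

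\textup{(ii)} In the flat coordinate, the average of $\Phi$ over the circle of radius $|y|$ is
\[|y|^{2-2\nu}\Phi_0+|y|^2R(Q-p)\Phi_k+o(|y|^2).\]
The error is $O(|y|^2)$ uniformly on compact sets of moduli.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ be the free field integral with $V_{Q-p-\chi}$ at $z_1$, the other $n-1$ insertions, and nothing at $z$. Applying Girsanov's theorem to $-\chi(\phi(z)-\phi(z_1))$ gives
\[\Phi=|y|^{2-2\nu}G_0(y)\,\big\langle e^{-\int w_y\,dM}\big\rangle,\qquad w_y(x)=e^{2g(x-z_1)-2g(x-z)},\]
where $G_0$ is smooth and $G_0(y)=G_0(0)(1+O(e^{-s}))$. Let $s'$ be the depth of $x$ on leg $1$, with $s'=0$ off the leg. Let $M_0$ be the mass off the leg. Under $\langle\cdot\rangle$, the radial process $B$ on the leg has drift $-(\chi+p)$.

(i) We may assume $s\geq1$. We have $|w_y-1|\lesssim e^{s'-s}+e^{2(s'-s)}$, and $w_y$ is bounded below off the leg. With $I_j=\int_{\rm leg}e^{js'}dM$, this gives
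\[\big|e^{-\int w_ydM}-e^{-\int dM}\big|\lesssim e^{-\nu s}e^{-cM_0}\big(1+I_1^\nu+I_2^{\nu/2}\big).\]
The effective drifts in $I_1$ and $I_2$ are $-(p+\chi/2)$ and $-p$. So $e^{-\gamma x_v}I_1$ and $e^{-\gamma x_v}I_2$ have bounded moments of orders slightly above $\nu$ and $\nu/2$. Condition on $B$ off the leg and apply H\"older's inequality. The remaining powers of $e^{x_v}$ only increase the charge of $v$, so the proof of Lemma \ref{lem:bound} gives (i). For moduli in a compact set the same argument applies to the other legs, after a M\"obius map in the case of the ends of $\mc C$.

(ii) By (i), the variation of $G_0$ contributes $O(|y|^{1+\nu})=o(|y|^{2\nu})$ to the average of $|y|^{2\nu-2}\Phi$. So we only need to expand the average of $\langle e^{-\int w_ydM}\rangle$. We now measure depths so that $|y|=e^{-s}$.

Let $M_j$, $j\geq1$, be the masses of the successive unit slabs of the leg. For $0<\theta<1$,
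\[\langle e^{-cM_0}M_j^\theta\rangle\lesssim e^{-\lambda j},\qquad\lambda=\theta\gamma(\chi+p)-\theta^2\gamma^2/2.\]
At $\theta=\nu$ we have $\lambda=2\nu$ and $d\lambda/d\theta=\gamma k>0$. Fix $\theta$ slightly larger than $\nu$, so that $\lambda>2\nu$.

Split $\int w_ydM=M^<_y+M^>_y$ at depth $s-1$. For $s'\leq s-1$, the weight $w_y$ is bounded below and equals $1+O(e^{s'-s})$. Its average over $\arg y$ is $1+O(e^{2(s'-s)})$. By Taylor's formula and the Cauchy--Schwarz inequality, the average of $e^{-M^<_y}$ differs from $e^{-\int dM}$ by
\[\lesssim e^{-cM_0}\sum_{j\geq0}\min(1,e^{2(j-s)})M_j^\theta.\]
The integral of this bound is $o(e^{-2\nu s})$. It remains to evaluate $\langle e^{-M_y^<}(e^{-M^>_y}-1)\rangle$.

For small $\delta>0$, the same moment bound lets us remove the depths in $[s-1,(1+\delta)s]$ from $M^>_y$, at a cost $o(e^{-2\nu s})$. At greater depths, $w_y=e^{2(s'-s)}(1+o(1))$. Use the Markov property on the circle at depth $s-1$. Inside it, replace the non-constant part of the harmonic extension by an independent harmonic function, chosen so that the field has covariance $-\log|x-x'|$ after rescaling. Beyond depth $(1+\delta)s$ this changes the field by $o(1)$, outside an event of superexponentially small probability. Finally, restore the removed depths for the new field.

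We have thus replaced $M_y^>$ by $(1+o(1))e^{\gamma B_{s-1}-2}\,\mathsf I$, where $\mathsf I$ is as in \eqref{eq:tail} and is independent of the field outside the circle. Given that field, \eqref{eq:tail} shows that the mean of $e^{-M^>_y}-1$ is $e^{2pB_{s-1}-2\nu}$ times a bounded factor. This factor tends to $R(Q-p)$ as $B_{s-1}\to-\infty$.

Weighting by $e^{2pB_{s-1}-2\nu}$ produces the factor $e^{-2\nu s}$. Down to depth $s-1$, it also turns $V_{Q-p-\chi}$ into $V_{Q+p-\chi}=V_{Q-k}$. The new drift is $-k<0$. Hence $B_{s-1}\to-\infty$, and $M_y^<$ tends to the total mass. Dominated convergence gives (ii).
\end{proof}

\subsubsection{The large moduli limit}
Pinching a neck and normalising gives a surface with two new marked points. Let $\Phi^{\rm node}_r$ be the string integrand on this surface, with momenta $r$ and $\chi-r$ at the new points. It is a product of two integrands if the surface is disconnected. For a cluster neck, $r$ is the momentum on the outer side.

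\begin{lemma}\label{lem:neck}
Let $e$ be active, and let $t_e\to\infty$ with the other coordinates fixed. Per unit $dt_e\,d\vartheta_e$,
\[\int_e\Phi\,d^2z\to\begin{cases}\frac1\chi\int_0^\chi\Phi_r^{\rm node}dr&\text{for a straight neck},\\[2pt]\frac{2\pi}\chi\mathbf 1_{0<r_S<\chi}\Phi^{\rm node}_{r_S}&\text{for the neck around }\{1\}\cup S.\end{cases}\]
Points at bounded distance from the ends of $e$ do not contribute to the limit.
\end{lemma}

\begin{proof}
For a cluster neck, $k_e=r_S$. By Lemma \ref{lem:bound}, it suffices to find the asymptotics of $\Phi$ when $r$ converges in $(0,\chi)$, and for a cluster neck only when $r\to r_S$. The nodal surface then satisfies the Seiberg bounds.

Condition on the radial process at the two ends of $e$, and weight the bridge by $e^{-\chi B_s}$. This produces the factor \eqref{eq:tent}. It also adds to the bridge a tent function, with slopes $-r$ and $-(\chi-r)$ starting from the two ends. Near the ends, the process therefore converges to independent Brownian motions with these drifts. Together with the weight $e^{-rx_v-(\chi-r)x_{v'}}$, these are exactly the radial parts of the insertions $V_{Q-r}$ and $V_{Q-\chi+r}$.

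The $Y$-masses of unit slabs have bounded mean. So the mass at distance more than $K$ from both ends tends to $0$ in probability as $K\to\infty$, uniformly in $t_e$. On the rest of the surface, the covariance of the non-radial part of the field differs from that on the nodal surface by an exponentially small harmonic kernel. Its law there converges in total variation, and its covariance with the field at $z$ tends to $0$. The integrals over $x_v,x_{v'}$ are dominated as in Lemma \ref{lem:bound}.

For a straight neck, keep the marked points at bounded positions and put $s=\Re z$. We get
\[F\sim\frac{e^{\chi^2s(t-s)/2t}}{\sqrt{2\pi t}}F_r^{\rm node},\qquad G\sim\frac{e^{-\chi^2s(t-s)/2t}}{\sqrt{2\pi t}}G_r^{\rm node},\]
the second estimate coming directly from the formula for $g$. After integration over the circle, $d^2z$ becomes $2\pi t\,dr/\chi$. This gives the first limit.

For a cluster neck, write $z_j-z_1=\varepsilon\zeta_j$ for $j\in S$, with one $\zeta_j$ equal to $1$. Shift $t_e$ and $s$ by constants so that $|\varepsilon|=e^{-t_e}$ and $|z-z_1|=e^{-s}$. The scale factors are those of Lemma \ref{lem:graph}. With sums over $\{1\}\cup S$,
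\begin{align*}
F&\sim|\varepsilon|^{\frac{Q^2}2-2\sum\Delta_j}\,(2\pi t_e)^{-1/2}e^{\chi^2s(t_e-s)/2t_e}F_r^{\rm node},\\
G&\sim|\varepsilon|^{-\frac{q^2}2-2\sum(1-\Delta_j)}\,e^{-t_e(r-r_S)^2/2}e^{-\chi^2s(t_e-s)/2t_e}G_{r_S}^{\rm node}.
\end{align*}
The Jacobian is $|\varepsilon|^{2|S|}$, so the powers of $|\varepsilon|$ cancel. Integrating the Gaussian against $2\pi t_e\,dr/\chi$ gives the second limit.
\end{proof}

\subsubsection{Conclusion}
Let $\mathfrak h$ be a smooth function on $\mc M_{\g,n}$ such that, in each chart, $\mathfrak h-\sum_et_e$ extends smoothly to the boundary. Let $\psi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We apply Lemma \ref{lem:weak} to
\[f=\psi(\mathfrak h/T)\,\overline{\mc P}\,\zeta_\varepsilon,\]
where $\zeta_\varepsilon$ is a product of radial cut-offs, which vanish within distance of order $\varepsilon$ of the marked points. Since $\overline{\mc P}$ is antiholomorphic in all the variables,
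\begin{equation}\label{eq:Lf}
\mc Lf=\psi(\mathfrak h/T)\,\overline{\mc P}\,\mc L\zeta_\varepsilon+T^{-1}\psi'(\mathfrak h/T)\,\overline{\mc P}\,\zeta_\varepsilon\,\xi\mathfrak h.
\end{equation}
We let $\varepsilon\to0$ and then $T\to\infty$.

\emph{The first term of \eqref{eq:Lf}.} A finite point $z_i\neq z_1$ contributes $O(\varepsilon^{2-2\chi|k_i|})$, which tends to $0$. At an end of $\mc C$, the leading term of $\overline{\mc P}$ has size $\varepsilon$ and mean zero on circles. By Lemma \ref{lem:fusion}(i), the end contributes $O(\varepsilon^{1-\chi|k_\pm|})$, which also tends to $0$.

Near $z_1$ we have $\xi\sim-y^{-1}\partial_y$ and $2\partial_z\log G\sim-\chi(q+p)/y$. Put $D=y\partial_y$ and use $\chi q=\chi^2-1$. Then
\[\overline{\mc P}\,\mc L\zeta_\varepsilon=-\chi^{-2}|y|^{-4}(D^2-\nu D)\zeta_\varepsilon,\]
up to terms of relative size $\varepsilon$ with mean zero on circles, and terms of relative size $\varepsilon^2$. By Lemma \ref{lem:fusion}(i), these corrections contribute $O(\varepsilon^{1-\nu})$. On radial functions $D=\frac12\partial_\ell$, where $\ell=\log|y|$. Hence
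\[\int e^{-2\nu\ell}(D^2-\nu D)\zeta_\varepsilon\,d\ell=0,\qquad\int(D^2-\nu D)\zeta_\varepsilon\,d\ell=-\frac\nu2.\]
By Lemma \ref{lem:fusion}(ii), the first term of \eqref{eq:Lf} contributes in the limit
\begin{equation}\label{eq:contact}
\frac{\pi p}\chi R(Q-p)\,\mc A_\g(k,k_I).
\end{equation}

\emph{The second term of \eqref{eq:Lf}.} As a function of $z$, $\xi\mathfrak h$ is the quadratic differential that represents the covector $\partial\mathfrak h$. This covector is a smooth section of the logarithmic cotangent bundle of $\overline{\mc M}_{\g,n}$. The fibres of that bundle are the quadratic differentials with at most simple poles at the marked points and double poles at the nodes. So $\xi\mathfrak h$ is bounded, and on the legs it is $O(e^{-s})$ with mean zero on circles. In the middle of a long neck it tends to $-\frac12$. Indeed $\xi\omega=-1$, and inside a cluster $\xi\log(z_i-z_j)\sim(z-z_i)^{-1}(z-z_j)^{-1}$.

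In a chart, split $\lim_{\varepsilon\to0}\int\Phi\,\overline{\mc P}\,\zeta_\varepsilon\,\xi\mathfrak h\,d^2z$ into the integrals $\mc I_e$ over the necks and a remainder. The remainder is $\lesssim\Pi$. On the pieces and the legs $i\neq1$ this is Lemma \ref{lem:bound}. On leg $1$, the circle average of the integrand is $\lesssim\Pi e^{-(1-\nu)s}$ by Lemma \ref{lem:fusion}(i). So the remainder contributes $O(1/T)$.

Lemma \ref{lem:bound} also gives $|\mc I_e|\lesssim\prod_{e'\neq e}t_{e'}^{-5/4}$, and shows that $\mc I_e\to0$ as $t_e\to\infty$ if $e$ is not active. If $e$ is active, the limit of $\mc I_e$ is given by Lemma \ref{lem:neck}. For fixed values of the other coordinates,
\[\frac1T\int\psi'(\mathfrak h/T)\,\mc I_e\,dt_e\,d\vartheta_e\to-2\pi\lim_{t_e\to\infty}\mc I_e,\]
and dominated convergence applies in those coordinates.

We sum over the charts with a partition of unity. The active cluster necks correspond to the non-empty subsets $S\subset J$. For the straight necks, the factor $\frac12$ of \eqref{eq:A1} multiplies the limit $\frac1{12}$ of $\mc P$. The second term of \eqref{eq:Lf} therefore contributes
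\[\frac{2\pi^2}\chi\sum_{\substack{\emptyset\ne S\subset J\\0<r_S<\chi}}\mc A_0(-p,k_S,\chi-r_S)\,\mc A_\g(r_S,k_{I\setminus S})+\frac{\pi\g}{24\chi}\int_0^\chi\mc A_0(-p,k_I,r,\chi-r)\,dr.\]
This and \eqref{eq:contact} add up to zero. Inserting \eqref{eq:tail}, \eqref{eq:norm} and $L(p)L(k)=L(r)L(\chi-r)=\chi^2$ gives \eqref{eq:rec}.\qed

\subsubsection{Heuristic interpretation of the recursion}\label{sec:heur}
Nothing in this paragraph is used in the proofs. The field inserted at $z$ underlies a generator of Witten's ground ring \cite{Wi}, and Lemma \ref{lem:weak} expresses its BRST invariance. The ground ring has long been used in physics to derive relations between amplitudes \cite{Ka,Ha,Ko}. Moduli integrals were reduced to boundary terms in \cite{BZ}, by means of the higher equations of motion. Here the current is instead paired with $\overline\wp$, which isolates a single amplitude with arbitrary momenta.

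The result has the shape of the topological recursion relations of \cite{DW}. Relations of this type were proposed for the compactified string in \cite{GM,HOP}. The method needs a holomorphic family of quadratic differentials with a normalised double pole at $z_1$. The obstruction to finding one is the class $\psi_1$, which vanishes on $\mc M_{\g,n}$ only for $\g\leq1$.

\subsection{Proof of Proposition \ref{prop:mm}}
We work with formal power series in the sources, whose coefficients are finite sums of exponentials $e^{u\sigma}$. We call $u$ the \emph{frequency}. We write $f_\pm$ for the parts of positive and negative frequency, $\oint f\,d\sigma$ for the constant term, and $f'=df/d\sigma$.

\subsubsection{The tree level solution}
We first recall the dispersionless Toda solution of \eqref{eq:flow}; compare \cite{HOP,AKK}. There is a unique pair $\X=e^\sigma(1+\mathsf x)$, $\Y=e^{-\sigma}(1+\mathsf y)$, where $\mathsf x$ has negative frequencies, $\mathsf y$ has non-negative frequencies and both vanish at $\mathsf t=0$, such that for all $r>0$
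\begin{equation}\label{eq:mom}
\oint\X^{-r}\Y\,d\X=r\mathsf t_r,\qquad-\oint\Y^{-r}\X\,d\Y=r\mathsf t_{-r},\qquad\oint\Y\,d\X=1.
\end{equation}
Indeed, the linearised equations prescribe each coefficient of $\mathsf x+\mathsf y$. In the same way, a variation of $(\X,\Y)$ within this class is determined by the form $\delta\Y\,d\X-\delta\X\,d\Y$. Differentiating \eqref{eq:mom} shows that this form is $dh_u$ for $\partial_u=\partial/\partial\mathsf t_u$, where
\[h_r=(\X^r)_+,\qquad h_{-r}=-(\Y^r)_-\qquad(r>0).\]

The series $\oint\X^r\Y\,d\X$ and $-\oint\Y^r\X\,d\Y$ have derivatives $\oint\X^rdh_u$ and $\oint\Y^rdh_u$. Integration by parts shows that these derivatives are symmetric in the two momenta. The two series also satisfy \eqref{eq:flow} at order $\hbar^0$, with $\lambda=\log\X$ and $W=\X\Y$. So they equal $\cor{T_{\pm r}}_0$, and
\begin{equation}\label{eq:two}
\cor{T_rT_u}_0=\oint\X^rdh_u,\qquad\cor{T_{-r}T_u}_0=\oint\Y^rdh_u.
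\end{equation}

For $u>0$ we have $e^{u\sigma}=\sum_{r>0}\frac1r(\oint\X^{-r}e^{u\sigma}d\sigma)h_r'$. At each order in the sources, $u-r$ takes finitely many values. Multiply by $e^{-u\tilde\sigma}$, where $\tilde\sigma>\sigma$, and integrate over $u$:
\[\frac1{\tilde\sigma-\sigma}=\int_0^\infty\X(\tilde\sigma)^{-r}h_r'(\sigma)\frac{dr}r.\]
Insert $dh_r=(r\X^r+\sum_{r'>0}\cor{T_rT_{r'}}_0\X^{-r'})d\lambda$ and integrate in $\lambda$. This gives
\[\log\frac{\sigma-\tilde\sigma}{\lambda-\tilde\lambda}=\sum_{u>0}\int_0^u\frac{\cor{T_rT_{u-r}}_0}{r(u-r)}e^{-r\tilde\lambda-(u-r)\lambda}dr.\]
On the diagonal we find, with braces denoting the Schwarzian derivative,
\begin{equation}\label{eq:diag}
\mathsf b=\tfrac16\{\sigma;\lambda\},\qquad\int_0^1\frac{\cor{T_rT_{1-r}}_0}{r(1-r)}dr=-\oint\log\frac{\X'}\X\,d\X.
\end{equation}

\subsubsection{The one-loop solution}
Put $\mathsf A=\X''/\X'$ and $\mathsf B=\Y''/\Y'$. Use \eqref{eq:diag}, the identity $\{\sigma;\lambda\}=\X^2\{\sigma;\X\}-\frac12$, and integration by parts. The explicit $\hbar^2$ term of \eqref{eq:flow} then contributes
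\[\frac1{24}\oint\Big(p(p-1)\Y^{p-2}\frac{d^2\Y}{d\X^2}+2p\Y^{p-1}\{\sigma;\X\}\Big)d\X=\oint\Y^pd\Xi,\qquad\Xi=\frac{\mathsf A'+\mathsf B'-\mathsf{AB}}{24\,\X'\Y'}.\]
The same function $\Xi$ appears in the $x$--$y$ symmetry of topological recursion \cite{EO}.

Put $\Omega^+=\sum_{r>0}\cor{T_r}_1\X^{-r}d\log\X$ and $\Omega^-=-\sum_{r>0}\cor{T_{-r}}_1\Y^{-r}d\log\Y$. At order $\hbar^2$, equation \eqref{eq:flow} says that $\Omega^+-\Omega^-+d\Xi$ integrates to zero against every $\Y^r$, $r>0$. The symmetry $k\mapsto-k$ exchanges $\X$ and $\Y$, reverses $\sigma$ and preserves $\Xi$. So this form also integrates to zero against every $\X^r$. It has no constant term, and hence vanishes, order by order in the sources. Separating the frequencies, we get
\begin{equation}\label{eq:one}
\cor{T_r}_1=-\oint h_r\,d\Xi\qquad(r>0).
\end{equation}

\subsubsection{The recursion}
Take sources at the momenta $k_i$, $i\in J$, and let $m=\max_{i\in J}|k_i|<k$. Put $p=1-k$ and $h=h_{-p}$. By \eqref{eq:mom}, $\X\Y$ is a series in powers $\Y^r$ with $r\leq m$. So the frequencies of $\X$ lie in $[1-m,1]$. Those of $h$ lie in $[-p,0)$. Therefore $h\,d\X=dH$, where the frequencies of $H$ lie in $[k-m,1)\subset(0,1)$. By \eqref{eq:two},
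\[H=-\sum_{0<r<1}c_rh_r,\qquad c_r=-\frac1r\oint\X^{-r}h\,d\X=\frac{\cor{T_{-p}T_{1-r}}_0}{r(1-r)}.\]
The derivation $\mc D=\sum_rc_r\partial_r$ corresponds to the form $-h\,d\X$. Hence $\mc D\X=0$ and $\mc D\Y=-h$.

Let $\g=0$. We claim that $\mc D\cor{T_{k_+}T_{k_-}}_0$ does not depend on the sources. There are three cases.
\begin{itemize}
\item If $k_\pm>0$, the correlator depends only on $\X$, so its derivative is zero.
\item If $k_+>0>k_-$, the derivative is $k_-\oint\Y^{|k_-|-1}h\,dh_{k_+}$. All the frequencies in the integrand exceed $k-|k_-|>0$, so it is zero.
\item If all the $k_i$ are negative, then $\Y=e^{-\sigma}$ and $\mc D\Y=e^{-p\sigma}$. The correlator depends only on $\Y$, so its derivative is constant.
\end{itemize}
Thus
\begin{equation}\label{eq:trr0}
\sum_{0<r<1}c_r\cor{T_rT_{k_+}T_{k_-}}_0=\text{const}.
\end{equation}

Let $\g=1$. We have $24\,\Xi\,\X'=(\mathsf A/\Y')'+\mathsf B'/\Y'$, and $h\mathsf B'/\Y'$ has only positive frequencies. So \eqref{eq:one} gives
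\[\sum_rc_r\cor{T_r}_1=\oint H\,d\Xi=-\oint\Xi\,h\,d\X=\frac1{24}\oint\frac{h'\mathsf A}{\Y'}d\sigma.\]
Now apply $\delta=\partial_{-p}$ to the second identity in \eqref{eq:diag}. Its right-hand side becomes $\oint\X''(\delta\X/\X')d\sigma$, where
\[\frac{\delta\X}{\X'}=\frac{\delta\Y}{\Y'}-\frac{h'}{\X'\Y'}.\]
The series $\X''\delta\Y/\Y'$ has only positive frequencies. So the result is $-\oint(h'\mathsf A/\Y')d\sigma$, and
\begin{equation}\label{eq:trr1}
\sum_{0<r<1}c_r\cor{T_r}_1=-\frac1{24}\int_0^1\frac{\cor{T_{-p}T_rT_{1-r}}_0}{r(1-r)}dr.
\end{equation}

Finally, take the coefficient of $\prod_{i\in J}\mathsf t_{k_i}$ in \eqref{eq:trr0} and \eqref{eq:trr1}. The term in which $c_r$ carries the sources in $S$ has $r=r_S$. Since $\mc S_0(-p,p)=p$, the term $S=\emptyset$ gives the left-hand side of \eqref{eq:rec}. With the signs in \eqref{eq:norm}, the other terms give its right-hand side.\qed

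\appendix
\section{The DOZZ formula and the initial values}\label{app:dozz}
Let $\gamma<2$. By \cite{KRV2}, $2\mc A_0(k_1,k_2,k_3)$ is the DOZZ constant with weights $Q-|k_i|$. For $k_1+k_2+k_3=q$ and our choice of $\mu$, the DOZZ formula reads
\[C_\gamma(Q-k_1,Q-k_2,Q-k_3)=\chi^{2-2\chi^{-2}}\frac{\Upsilon'(0)}{\Upsilon(1/\chi)}\prod_{i=1}^3\frac{\Upsilon(k_i)}{\Upsilon(k_i+1/\chi)}=\prod_{i=1}^3\frac\chi{l(k_i/\chi)}.\]
Here $\Upsilon=\Upsilon_{\gamma/2}$. We used $\Upsilon(x+1/\chi)=l(x/\chi)\chi^{2x/\chi-1}\Upsilon(x)$, which also gives $\Upsilon(1/\chi)=\Upsilon'(0)$. If $k_i=-p<0$, replacing the weight $Q+p$ by $Q-p$ multiplies the constant by $R(Q-p)$. This turns the $i$-th factor into $L(-p)$. Hence $a_0=1$.

On the torus, the momentum $q$ corresponds to $V_\gamma$. Since $\int M(\T_\omega)e^{-M(\T_\omega)}dc=1/\gamma$, translation invariance gives $FG=(\gamma\mu)^{-1}(2\pi t)^{-2}$. The fundamental domain has $\int t^{-2}d^2\omega=\pi/3$. So $\mc A_1(q)=1/(24\pi\gamma\mu)=L(q)/48$, that is, $a_1(q)=\frac1{24}$.

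\section{The BPZ equations}\label{app:bpz}
We prove \eqref{eq:bpz}. On the sphere, \cite{KRV1} shows that under the Seiberg bounds
\[\Big(\chi^{-2}\partial_z^2+\sum_i\frac{\partial_{z_i}}{z-z_i}+\sum_i\frac{\Delta_i}{(z-z_i)^2}\Big)F=0.\]
Direct differentiation gives the same equation for $G$, with $-\chi^{-2}$ and $1-\Delta_i$ in place of $\chi^{-2}$ and $\Delta_i$. Conformal covariance turns these into \eqref{eq:bpz} on $\mc C$, with $\mathsf c=\chi^2/16-(k_+^2+k_-^2)/8$.

On the torus, let $\nabla$ be the derivative in $\omega$ at fixed lattice coordinates of all the points. Put $\hat Z=Z-\Re x/t=-2\partial g$. On translation invariant functions,
\begin{equation}\label{eq:xi}
\xi=-\nabla+\sum_i\hat Z(z-z_i)\partial_{z_i}.
\end{equation}
The heat equation $\partial_\omega\log E=\frac32\mathsf e-\frac12(Z'+Z^2)$ gives $\nabla g=\frac14(\hat Z^2-\wp)-\frac{\mathsf e}2$. We also use the classical identity
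\[(\hat Z(u)+\hat Z(v)+\hat Z(w))^2=\wp(u)+\wp(v)+\wp(w),\qquad u+v+w=0.\]
Letting $\xi$ act on the points $x$ and $y$, we obtain
\begin{align*}
\xi g(x-y)&=-\tfrac12\hat Z(z-x)\hat Z(z-y)+\nabla g(z-x)+\nabla g(z-y)+\tfrac32\mathsf e,\\
\xi g(z-x)&=\tfrac12\hat Z(z-x)^2-\nabla g(z-x).
\end{align*}

Place charges $b_j$ at points $x_j$, with $\sum_jb_j=\chi$. Put $\Delta_j=\frac{b_j}2(Q-\frac{b_j}2)$ and
\[U=\sum_{j<j'}b_jb_{j'}g(x_j-x_{j'})-\chi\sum_jb_jg(z-x_j).\]
In $\chi^{-2}(\partial_zU)^2+\xi U$ the products $\hat Z(z-x_j)\hat Z(z-x_{j'})$ cancel, and by neutrality so do the squares. What remains is
\begin{equation}\label{eq:free}
\Big(\chi^{-2}\partial_z^2+\xi-\sum_j\Delta_jZ'(z-x_j)+\tfrac34\chi^2\mathsf e\Big)\,t^{-1/2}e^U=0.
\end{equation}
Replacing $\chi$ by $i\chi$ and $b_j$ by $i\beta_j$ gives the equation for $G$, with $\mathsf c=\frac34\chi^2\mathsf e$.

For $F$, put $\alpha_i=Q-|k_i|$ and $N=(\chi-\sum_i\alpha_i)/\gamma<0$. Let $g+C$ be the covariance of $X$, and let $U_0$ be the function $U$ formed with the charges $\alpha_i$ alone. By Girsanov's theorem, $F$ is a constant times
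\[t^{-1/2}e^{U_0-\gamma^2CN(N-1)/2}\,\E[\mathsf M^N].\]
Here $\mathsf M$ is the total mass of the measure $d\mathsf M=w\,e^{\gamma X-\frac{\gamma^2}2\E X^2}d^2x$, with $w=e^{\gamma\sum_i\alpha_ig(x-z_i)-2g(x-z)}$.

If $N$ were a positive integer, this would be $t^{-1/2}e^U$ integrated over $N$ extra charges $\gamma$. These have dimension $1$, and
\[\hat Z(z-x)\partial_x-Z'(z-x)=\partial_x\circ\hat Z(z-x)-\frac1{2t}.\]
The first term integrates to zero, and the second is $-\nabla$ applied to the area element. So \eqref{eq:free} would give the equation for $F$.

For general $N$, first take a smooth field with covariance $\mathsf K$ and a smooth weight $w$. For $f$ symmetric in the second formula, put
\[[f]_1=N\,\E\Big[\mathsf M^{N-1}\!\int f\,d\mathsf M\Big],\qquad[f]_2=\tfrac{N(N-1)}2\,\E\Big[\mathsf M^{N-2}\!\iint f\,d\mathsf M\,d\mathsf M\Big].\]
Gaussian integration by parts gives
\begin{align*}
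\delta\,\E[\mathsf M^N]&=[\delta\log w]_1+\gamma^2[\delta\mathsf K]_2,\\
\partial_z^2\,\E[\mathsf M^N]&=[\partial_z^2w/w]_1+2[\partial_z\log w\otimes\partial_z\log w]_2.
\end{align*}
The first expression vanishes when $\delta$ is the flow of a vector field acting on $w\,d^2x$ and $\mathsf K$. Moreover $[f(x)+f(y)]_2=(N-1)[f]_1$ and $[1]_1=N\E[\mathsf M^N]$. These are the rules for sums over $N$ points and over their pairs, and the computation above uses no others. So it applies to every real $N$.

Finally, mollify $X$, and the functions $g(x-z_i)$ in $w$, at scale $\varepsilon$ in lattice coordinates. The factor $e^{-2g(x-z)}\asymp|x-z|^2$ is already smooth, and it absorbs the poles at $x=z$. The equation then holds up to the errors $[\xi(g_\varepsilon-g)(x-z_i)]_1$ and $[\xi(g_\varepsilon-g)(x-y)]_2$.

The functions $\nabla g_\varepsilon$ and $|x|\,|\partial g_\varepsilon(x)|$ are uniformly bounded. So the two kernels are $O(|z-x|^{-1})$ and $O(|z-x|^{-1}|z-y|^{-1})$. They tend to $0$ locally uniformly away from $x=z_i$ and $x=y$. The limit measure has no atoms, so the integrals tend to $0$ in probability. They are uniformly integrable by the moment bounds of Section \ref{sec:gmc} and the inequality
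\[\Big(\int|z-x|^{-1}d\mathsf M\Big)^2\leq\mathsf M\int|z-x|^{-2}d\mathsf M.\]
Thus the errors tend to $0$, boundedly on compact sets of parameters. This proves \eqref{eq:bpz} in the sense of distributions.

\begin{thebibliography}{BGKRX}
\bibitem[AKK]{AKK} S. Alexandrov, V. Kazakov, I. Kostov, \emph{Time-dependent backgrounds of 2D string theory}, Nucl. Phys. B 640 (2002).
\bibitem[APS]{APS} J. Aru, E. Powell, A. Sep\'ulveda, \emph{Critical Liouville measure as a limit of subcritical measures}, arXiv:1802.08433.
\bibitem[BRY]{BRY} B. Balthazar, V. Rodriguez, X. Yin, \emph{The $c=1$ string theory S-matrix revisited}, arXiv:1705.07151.
\bibitem[Ba]{Ba} G. Baverez, \emph{Modular bootstrap agrees with path integral in the large moduli limit}, arXiv:1805.09766.
\bibitem[BGKRX]{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes, Y. Xie, \emph{Virasoro conformal blocks and modular functor from Liouville CFT}, arXiv:2610.03540.
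\bibitem[BZ]{BZ} A. Belavin, Al. Zamolodchikov, \emph{Integrals over moduli spaces, ground ring, and four-point function in minimal Liouville gravity}, Theor. Math. Phys. 147 (2006).
\bibitem[BK]{BK} M. Bershadsky, I. Klebanov, \emph{Genus-one path integral in two-dimensional quantum gravity}, Phys. Rev. Lett. 65 (1990).
\bibitem[CWYZ]{CWYZ} S. Christian, Y. Wang, X. Yin, Y. Zhang, \emph{A sojourn through $c=1$ string theory}, arXiv:2611.03792.
\bibitem[CER]{CER} S. Collier, L. Eberhardt, V. Rodriguez, \emph{$c=1$ strings as a matrix integral}, arXiv:2604.06301.
\bibitem[DKRV]{DKRV} F. David, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Liouville quantum gravity on the Riemann sphere}, Comm. Math. Phys. 342 (2016).
\bibitem[DRV]{DRV} F. David, R. Rhodes, V. Vargas, \emph{Liouville quantum gravity on complex tori}, J. Math. Phys. 57 (2016).
\bibitem[DFK]{DFK} P. Di Francesco, D. Kutasov, \emph{World sheet and space-time physics in two-dimensional (super)string theory}, Nucl. Phys. B 375 (1992).
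\bibitem[DMP]{DMP} R. Dijkgraaf, G. Moore, R. Plesser, \emph{The partition function of 2D string theory}, Nucl. Phys. B 394 (1993).
\bibitem[DW]{DW} R. Dijkgraaf, E. Witten, \emph{Mean field theory, topological field theory, and multi-matrix models}, Nucl. Phys. B 342 (1990).
\bibitem[Eh]{Eh} A. Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. 53 (1983).
\bibitem[EO]{EO} B. Eynard, N. Orantin, \emph{Topological expansion of mixed correlations in the Hermitian 2-matrix model and $x$--$y$ symmetry of the $F_g$ invariants}, J. Phys. A 41 (2008).
\bibitem[GM]{GM} D. Ghoshal, S. Mukhi, \emph{Topological Landau--Ginzburg model of two-dimensional string theory}, arXiv:hep-th/9312189.
\bibitem[GKRV1]{GKRV1} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Conformal bootstrap in Liouville theory}, Acta Math. 233 (2024).
\bibitem[GKRV2]{GKRV2} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.
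\bibitem[GRV]{GRV} C. Guillarmou, R. Rhodes, V. Vargas, \emph{Polyakov's formulation of 2d bosonic string theory}, Publ. Math. IH\'ES 130 (2019).
\bibitem[Ha]{Ha} K. Hamada, \emph{Ward identities of $W_\infty$ symmetry and higher genus amplitudes in 2D string theory}, arXiv:hep-th/9509025.
\bibitem[HOP]{HOP} A. Hanany, Y. Oz, R. Plesser, \emph{Topological Landau--Ginzburg formulation and integrable structure of 2d string theory}, arXiv:hep-th/9401030.
\bibitem[Ka]{Ka} S. Kachru, \emph{Quantum rings and recursion relations in 2D quantum gravity}, arXiv:hep-th/9201072.
\bibitem[Ko]{Ko} I. Kostov, \emph{Boundary ground ring in 2D string theory}, arXiv:hep-th/0312301.
\bibitem[KRV1]{KRV1} A. Kupiainen, R. Rhodes, V. Vargas, \emph{Local conformal structure of Liouville quantum gravity}, Comm. Math. Phys. 371 (2019).
\bibitem[KRV2]{KRV2} A. Kupiainen, R. Rhodes, V. Vargas, \emph{Integrability of Liouville theory: proof of the DOZZ formula}, Ann. of Math. 191 (2020).
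\bibitem[MPR]{MPR} G. Moore, R. Plesser, S. Ramgoolam, \emph{Exact S-matrix for 2D string theory}, arXiv:hep-th/9111035.
\bibitem[Po]{Po} A. Polyakov, \emph{Quantum geometry of bosonic strings}, Phys. Lett. B 103 (1981).
\bibitem[Pow]{Pow} E. Powell, \emph{Critical Gaussian multiplicative chaos: a review}, arXiv:2006.13767.
\bibitem[Wi]{Wi} E. Witten, \emph{Ground ring of two-dimensional string theory}, Nucl. Phys. B 373 (1992).
\end{thebibliography}

\end{document}
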